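\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\newcommand{\THH}{\mathrm{THH}}
\newcommand{\coTHH}{\mathrm{coTHH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
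\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Kbar}{\overline{K}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Trace methods for comodules]{Trace Methods for Comodules and the Algebraic $K$-Theory of Chromatic Localizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic $K$-theory, topological coHochschild homology, comodule, chromatic localization}
\subjclass[2020]{Primary: 19D55, 19D10; Secondary: 16T15, 55P42, 55P43}

\begin{document}

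\begin{abstract}
The Dundas--Goodwillie--McCarthy theorem reduces the algebraic $K$-theory of a connective ring spectrum to algebra and topological cyclic homology. We prove such a reduction for categories of comodules, with connectivity replaced by finite global dimension of the homology coalgebra. The result applies at every height $n$: to the $E(n)$-local sphere when $p>n+1$, and to compact $K(n)$-local spectra when $p-1$ does not divide $n$. For $p>n+1$ it also describes the $E(n)$-localized $A$-theory of spaces with polynomial cohomology, using a filtration of topological coHochschild homology. We deduce the $K$-theory of the $E(n)$-local sphere away from $p$, and integrally in a range of degrees.
\end{abstract}
\maketitle

\section{Introduction}

Topological coHochschild homology is of interest in algebraic $K$-theory because it receives a trace map. For a simply connected space $X$ this map is
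\[
A(X)\simeq K(\Sigma^\infty_+\Omega X)\longrightarrow \THH(\Sigma^\infty_+\Omega X)\simeq \coTHH(\Sigma^\infty_+X).
\]
Bohmann, Gerhardt, H\o genhaven, Shipley and Ziegenhagen \cite{BGHSZ} compute the homology of the target when $X$ has polynomial cohomology. Hess and Shipley \cite{HeSh} describe the source, along with versions localized at a homology theory, as the $K$-theory of comodules. The localized versions go back to Waldhausen \cite{Wal}, who proposed studying $A(X)$ one chromatic height at a time.

Traces compute $A(X)$ because $\Sigma^\infty_+\Omega X$ is connective, so that the theorem of Dundas, Goodwillie and McCarthy \cite{DGM} applies. Chromatic localization destroys connectivity, even when $X$ is a point. At height one this difficulty was overcome by Blumberg and Mandell \cite{BM} for topological $K$-theory, and by Levy \cite{Levy} for the $K(1)$-local sphere. Both arguments use a localization sequence that compares the given ring with a bounded below one. Antieau, Barthel and Gepner \cite{ABG} showed that the sequence predicted by Rognes for the Johnson--Wilson theory $E(n)$ fails for $n>1$.

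In this paper we prove a trace theorem that makes no assumption of connectivity. Let $\cC$ be the category of compact objects in a stable $\infty$-category, and let $H$ be a homology theory on the latter with values in comodules. We call $H$ \emph{regular} if it detects zero objects, has an Adams spectral sequence, and takes values in a locally Noetherian category of finite global dimension; see Definition \ref{defn:regular}. Write $\cA$ for the abelian category of Noetherian comodules and $\sigma$ for its shift of grading. From $H$ we construct a cyclotomic spectrum $\THH^+(\cC)$ with a map to $\THH(\cC)$, and we set $\TC^+(\cC)=\TC(\THH^+(\cC))$.

\begin{thm}\label{thm:A}
If $H$ is regular, then $\THH^+(\cC)$ is bounded below and there is a fiber sequence
\[
\TC^+(\cC)\longrightarrow K(\cC)\longrightarrow \cofib\bigl(1+\sigma\colon K(\cA)\to K(\cA)\bigr).
\]
\end{thm}

The right hand term depends only on an abelian category, and can be computed by localization and d\'evissage. For the left hand term we give a spectral sequence. Like the coB\"okstedt spectral sequence of \cite{BGHSZ}, it starts from an invariant of the homology coalgebra. Let $\Theta_j$ be the topological Hochschild homology of the bounded derived category of $\cA$, with coefficients twisted by $\sigma^{-j}$.

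\begin{thm}\label{thm:B}
If $H$ is regular of dimension at most $d$, then $\THH(\cC)$ has an exhaustive decreasing filtration by spectra $\Fil^j$, $j\in\Z$, with $\Fil^1=\THH^+(\cC)$. The spectrum $\Fil^j$ is $(j-d)$-connective, and there are cofiber sequences
\[
\Sigma^j\Theta_j\longrightarrow \Fil^j/\Fil^{j+1}\longrightarrow\Sigma^{j+1}\Theta_j .
\]
\end{thm}

We then apply these results to the chromatic localizations. Fix a prime $p$, let $L_n$ denote localization at $E(n)$, and let $\Sp^\omega_{K(n)}$ be the category of compact $K(n)$-local spectra.

\begin{thm}\label{thm:C}
Let $n\geq 1$.
\begin{enumerate}
\item Suppose $p>n+1$. Let $X$ be a simply connected space of finite type such that $H^*(X;\Z_{(p)})$ is polynomial on finitely many generators of even degree. There is a fiber sequence
\[
\TC^+\longrightarrow K(L_n\Sigma^\infty_+\Omega X)\longrightarrow K(\Z_{(p)})\oplus\Sigma K(\F_p),
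\]
where $\THH^+$ is a bounded below stage in a filtration of $L_n\coTHH(\Sigma^\infty_+X)$.
\item Suppose $p-1$ does not divide $n$. There is a fiber sequence
\[
\TC^+\longrightarrow K(\Sp^\omega_{K(n)})\longrightarrow K(\F_p)\oplus\Sigma K(\F_p).
\]
\item In (2), and in (1) when $X$ is a point, the groups $\pi_i\TC^+$ are $p$-power torsion, and they vanish for $i<2p-n^2-n-4$.
\end{enumerate}
\end{thm}

Part (1) covers the classifying spaces of tori, $U(m)$, $SU(m)$ and $Sp(m)$ studied in \cite{BGHSZ}. When $X$ is a point, it describes the $n$th stage $K(L_n\sphere)$ of Waldhausen's tower. For large $p$, part (3) determines the Grothendieck group of $\Sp^\omega_{K(n)}$, about which Hovey and Strickland asked in \cite[Section 16]{HS99}. To our knowledge, descriptions of these $K$-theory spectra by trace methods were previously available only at height one. We do not evaluate the $p$-primary part of $\TC^+$ outside the stated range. Our method also does not reach the remaining primes, whereas \cite{Levy} includes $p=2$.

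The proof passes through a category $\cS$ of synthetic objects, in the sense of Pstr\k{a}gowski \cite{Pst} and Patchkoria--Pstr\k{a}gowski \cite{PP}. This category maps both to $\cC$ and to the derived category of $\cA$. The first functor is a localization whose kernel has a bounded $t$-structure. This use of the theorem of the heart follows Barwick and Lawson \cite{BL}, and the $t$-structure is a quotient of one used by Neeman \cite{Nee} and by Ramzi, Sosnilo and Winges \cite{RSW}. The second functor behaves like the map from a connective ring spectrum to its $\pi_0$. To make this precise we resolve $\cS$ by finitely many connective categories, a strategy due to Levy and Sosnilo \cite{LS}. The new point is that regularity makes both arguments available for the same category $\cS$, so that no bounded below ring approximating $L_n\sphere$ is needed.

Section \ref{sect:definitions} introduces regular homology theories and verifies regularity in our examples. In Section \ref{sect:synthetic} we construct $\cS$ and establish the properties we need. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sect:trace}, and Theorem \ref{thm:C} in Section \ref{sect:computations}. The resolution argument is given in Appendix \ref{appendix}.

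\section{Regular homology theories: Definitions and examples}\label{sect:definitions}

We work with $\infty$-categories. Small stable $\infty$-categories are taken to be idempotent complete, and so are their Verdier quotients. A set of objects \emph{generates} such a category if its thick closure is everything. We write $\map(x,y)$ for a mapping spectrum and $[x,y]$ for its $\pi_0$. A spectrum is \emph{$m$-connective} if its homotopy vanishes in degrees less than $m$. The letter $K$ denotes nonconnective $K$-theory.

\begin{defn}\label{defn:regular}
Let $\cX$ be a compactly generated stable $\infty$-category, and let $\cG$ be a locally Noetherian Grothendieck abelian category with an autoequivalence $\sigma$. Let $H\colon\cX\to\cG$ be a homological functor with a natural isomorphism $H\Sigma\cong\sigma H$. We call $H$ \emph{regular of dimension at most $d$} if the following hold.
\begin{enumerate}
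\item The functor $H$ preserves filtered colimits and takes compact objects to Noetherian objects. If $Hx=0$ then $x=0$.
\item For each injective $I\in\cG$ there is an object $x_I$ with $Hx_I\cong I$ such that $H\colon [x,x_I]\to\Hom(Hx,I)$ is bijective for all $x$.
\item We have $\Ext^s_{\cG}=0$ for $s>d$.
\end{enumerate}
We write $\cC\subset\cX$ for the compact objects and $\cA\subset\cG$ for the Noetherian objects, and put
\[
\Kbar(\cA)=\cofib\bigl(1+\sigma\colon K(\cA)\to K(\cA)\bigr).
\]
\end{defn}

It is enough to check (3) on pairs of Noetherian objects. This follows from Baer's criterion, since $\Ext^s(M,-)$ preserves filtered colimits when $M$ is Noetherian.

Conditions (1) and (2) hold for comodules over a flat coalgebra in bimodules, also called a coring. The following lemma applies in particular to the forgetful functor on any compactly generated category of such comodules.

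\begin{lemma}\label{lem:coring}
Let $R$ be an $E_1$-ring spectrum with $R_*$ graded commutative and Noetherian. Let $\cX$ be compactly generated and stable, and let $U\colon\cX\to\Mod_R$ be a conservative functor with a colimit preserving right adjoint $V$. Suppose that $\Gamma=\pi_*UV(R)$ is flat as a right $R_*$-module. Then $H=\pi_*U$ takes values in the category $\cG$ of graded left $\Gamma$-comodules, $\cG$ is locally Noetherian, and conditions (1) and (2) hold. The Noetherian comodules are those finitely generated over $R_*$.
\end{lemma}

\begin{proof}
The comonad $UV$ preserves colimits, so it is given by tensoring with the bimodule $UV(R)$. By flatness $\pi_*UV(M)\cong\Gamma\otimes_{R_*}\pi_*M$. Thus $\Gamma$ is a flat coring, $\cG$ is a Grothendieck category, and $Hx$ is a comodule.

Let $(M,\psi)$ be a comodule and $m\in M$. Choose a finitely generated submodule $N$ with $\psi(m)\in\Gamma\otimes N$. Then $\psi^{-1}(\Gamma\otimes N)$ is a subcomodule containing $m$, and it lies in $N$ by counitality. This proves the assertions about $\cG$. Since $V$ preserves colimits, $U$ preserves compact objects, and (1) follows.

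For an injective $R_*$-module $J$, let $R_J$ be the $R$-module representing the functor $\Hom_{R_*}(\pi_*(-),J)$. Then $V(R_J)$ satisfies (2) for $I=\Gamma\otimes J$. Every injective comodule is a retract of one of these, and idempotents split in the homotopy category of $\cX$.
\end{proof}

Here are the examples to which we return in Section \ref{sect:computations}.

\begin{ex}\label{ex:ring}
Take $U$ to be the identity of $\Mod_R$. Then $\pi_*$ is regular whenever $R_*$ is graded commutative, Noetherian and of finite graded global dimension. This includes periodic spectra such as $E(n)$.
\end{ex}

For the remaining examples, fix $n\geq1$ and let $E=E(n)$, so that
\[
E_*=\Z_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}].
\]
Put $v_0=p$ and $I_j=(v_0,\dots,v_{j-1})$; thus $I_0=0$ and $I_{n+1}=E_*$. We use two results of Hovey and Strickland \cite{HS05}.
\begin{itemize}
\item[(HS1)] Each finitely generated $E_*E$-comodule has a finite filtration whose quotients are shifts of the comodules $E_*/I_j$, $0\leq j\leq n$.
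\item[(HS2)] The primitives of $E_*/I_j$ are $\Z_{(p)}$ for $j=0$, $\F_p[v_j]$ for $0<j<n$, and $\F_p[v_n^{\pm1}]$ for $j=n$.
\end{itemize}
For $0\le j\le n$ there is a short exact sequence of comodules
\begin{equation}\label{eq:koszul}
0\to\sigma^{2p^j-2}E_*/I_j\xrightarrow{\ v_j\ }E_*/I_j\to E_*/I_{j+1}\to0 .
\end{equation}

\begin{ex}\label{ex:Ln}
Let $\cX$ be the category of $E$-local spectra. Since $L_n$ is smashing, $\cX=\Mod_{L_n\sphere}$. Lemma \ref{lem:coring} applies to $U=E\otimes-$, with $\Gamma=E_*E$. For $p>n+1$, the category of $E_*E$-comodules has global dimension at most $n^2+n$ \cite[Theorem 2.4]{Pst21}. At these primes $E_*(-)$ is therefore regular of dimension at most $n^2+n$.
\end{ex}

\begin{ex}\label{ex:Kn}
Let $\cX$ be the monochromatic category, which consists of the $E$-local spectra whose $E$-homology is $I_n$-power torsion. It is equivalent to the $K(n)$-local category and is compactly generated \cite{HS99}, so $\cC\simeq\Sp^\omega_{K(n)}$. Let $\cG$ be the category of $I_n$-power torsion comodules and $H=E_*(-)$.

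The injective hull $J$ of an $I_n$-power torsion $E_*$-module is again $I_n$-power torsion, and so is $E_*E\otimes J$ because $I_n$ is invariant. Hence injectives of $\cG$ are injective among all comodules, and conditions (1) and (2) follow as in Lemma \ref{lem:coring}.

Suppose $p-1$ does not divide $n$. Morava's vanishing theorem says that the groups $\Ext^{s,*}_{E_*E}(E_*,E_*/I_n)$ are zero for $s>n^2$; see \cite[Chapter 6]{Rav}. By \eqref{eq:koszul}, the groups $\Ext^{s,*}(E_*/I_n,E_*/I_n)$ vanish for $s>n^2+n$. By (HS1), $H$ is regular of dimension at most $n^2+n$.
\end{ex}

The last example uses the coalgebra structure on a suspension spectrum. Let $X$ be as in Theorem \ref{thm:C}, with $r$ polynomial generators. Let
\[
\cX=\Fun(X,\Mod_{L_n\sphere})\simeq\Mod_{L_n\Sigma^\infty_+\Omega X},\qquad U(N)=E\otimes\colim_X N .
\]
The right adjoint of $U$ forms constant diagrams, and $\Gamma=\pi_*(E\otimes\Sigma^\infty_+X\otimes E)$.

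\begin{prop}\label{prop:space}
If $p>n+1$, then $\pi_*U$ is regular. The base point of $X$ induces an equivalence from the $K$-theory of Noetherian $E_*E$-comodules to that of Noetherian $\Gamma$-comodules.
\end{prop}

\begin{proof}
We first show that $U$ is conservative. Write $MU$ for the $p$-local complex cobordism spectrum, and lift the polynomial generators to reduced classes $c_1,\dots,c_r\in MU^*(X)$. By the Atiyah--Hirzebruch spectral sequence, $MU_*(X)$ is free on a basis dual to the monomials in the $c_i$. In $\Fun(X,\Mod_{MU})$, let $Z$ be the tensor product of the fibers of the maps $c_i\colon \mathbf{1}\to\Sigma^{|c_i|}\mathbf{1}$. Cap product with $c_i$ is surjective on the joint kernel of $c_1,\dots,c_{i-1}$. So $\pi_*\colim_XZ$ is the joint kernel of all the $c_i$, which is $MU_*$ on the class of a point.

Let $\iota$ be the inclusion of the base point. The $c_i$ vanish there, so the counit $\iota_!MU\to\mathbf{1}$ lifts to a map $\iota_!MU\to Z$, which is an equivalence on colimits. Its cofiber is a bounded below local system on a simply connected space with zero colimit, and hence is zero. Thus $\iota_!MU$ lies in the thick subcategory generated by $\mathbf 1$. If $U(N)=0$, it follows that
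\[
E\otimes\iota^*N\simeq\colim_X\bigl((E\otimes N)\otimes_{MU}\iota_!MU\bigr)=0,
\]
so $N=0$.

The skeleta of $X$ give an increasing coring filtration $\Gamma_m$ of $\Gamma$, with $\Gamma_0=E_*E$ and associated graded $E_*E\otimes H_*(X;\Z_{(p)})$. In particular $\Gamma$ and all $\Gamma/\Gamma_m$ are flat, and Lemma \ref{lem:coring} applies. A comodule $M$ is the union of the subcomodules $\psi^{-1}(\Gamma_m\otimes M)$, whose successive quotients are $\Gamma_0$-comodules by coassociativity. Quillen's d\'evissage theorem \cite{Qui} now gives the statement about $K$-theory.

Finally, filter the cobar complex computing $\Ext_\Gamma(E_*,E_*)$ by skeleta. The filtration is exhaustive and bounded below. The cohomology of its associated graded is the tensor product of $\Ext_{E_*E}(E_*,E_*)$ with an exterior algebra on $r$ classes of cohomological degree one. Hence $\Ext^{s,*}_\Gamma(E_*,E_*)=0$ for $s>n^2+n+r$. By the preceding paragraph, (HS1) and \eqref{eq:koszul}, the global dimension is at most $n^2+2n+r$.
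\end{proof}

\section{Synthetic objects for a regular homology theory}\label{sect:synthetic}

Fix a regular homology theory $H\colon\cX\to\cG$ of dimension at most $d$, and let $\cD$ be the bounded derived $\infty$-category of $\cA$. Since $\cG$ is locally Noetherian, Ext groups between objects of $\cA$ are the same in $\cD$ and in $\cG$. In this section we construct exact functors
\[
\cC\xleftarrow{\ Q\ }\cS\xrightarrow{\ F\ }\cD .
\]
The construction is a form of those in \cite{Pst,PP}. We give proofs because we need precise control of compact objects.

Let $\cP$ be the $\infty$-category of additive functors $\cC^{\mathrm{op}}\to\Sp$. It has a pointwise $t$-structure whose heart $\cP^\heartsuit$ consists of the additive presheaves of abelian groups. For $y\in\cX$ put
\[
\nu y=\tau_{\geq0}\map(-,y)\in\cP .
\]
For $x\in\cC$ we have $\map(\nu x,N)\simeq N(x)$, and these objects $\nu x$ are compact generators. Colimit preserving functors from $\cP$ to a presentable stable $\infty$-category correspond, by restriction along $\nu$, to additive functors on $\cC$.

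For a cofiber sequence $x\to y\to z$ in $\cX$, the long exact sequence gives
\begin{equation}\label{eq:threeterm}
\cofib\bigl(\cofib(\nu x\to\nu y)\to\nu z\bigr)\simeq\coker\bigl([-,y]\to[-,z]\bigr)\in\cP^\heartsuit .
\end{equation}
The presheaves arising in this way from sequences in $\cC$ are exactly the finitely presented ones. They form an abelian subcategory $\cF\subset\cP^\heartsuit$ closed under extensions, the Freyd envelope of $\cC$. By \eqref{eq:threeterm} they are compact in $\cP$.

By the universal property of the Freyd envelope, $H$ extends to an exact functor $\cF\to\cA$, and hence to an exact colimit preserving functor $\widehat H\colon\cP^\heartsuit\to\cG$. It takes $[-,y]$ to $Hy$ for every $y\in\cX$. Let $\cN\subset\cF$ be the kernel of $\cF\to\cA$. We call a cofiber sequence \emph{$H$-exact} if $H$ takes it to a short exact sequence; equivalently, $\widehat H$ kills the presheaf \eqref{eq:threeterm}.

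\begin{lemma}\label{lem:freyd}
The right adjoint $M\mapsto\Hom(H(-),M)$ of $\widehat H$ is fully faithful. The kernel of $\widehat H$ consists of the filtered colimits of objects of $\cN$, and $\cF/\cN\simeq\cA$.
\end{lemma}

\begin{proof}
The right adjoint takes an injective $I$ to $[-,x_I]$, so the counit is an isomorphism on injectives. By left exactness it is always an isomorphism. Thus $\widehat H$ is a Gabriel quotient functor. Its right adjoint preserves filtered colimits because $H(\cC)\subset\cA$. The remaining assertions hold for any such quotient of a locally coherent category \cite[Section 2]{Kra}.
\end{proof}

\begin{defn}\label{defn:S}
Let $\cS$ be the quotient of the category $\cP^\omega$ of compact objects by the thick subcategory $\langle\cN\rangle$ generated by $\cN$. The assignments $\nu x\mapsto x$ and $\nu x\mapsto Hx$ define exact functors on $\cP^\omega$ which kill $\cN$, by \eqref{eq:threeterm}. We denote the induced functors by $Q\colon\cS\to\cC$ and $F\colon\cS\to\cD$.
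\end{defn}

We identify $\Ind\cS$ with the subcategory of \emph{local} presheaves, those taking $H$-exact sequences in $\cC$ to fiber sequences. It is closed under colimits in $\cP$. Let $L\colon\cP\to\Ind\cS$ be the localization. By Lemma \ref{lem:freyd}, $L$ kills every bounded presheaf whose homotopy presheaves lie in the kernel of $\widehat H$. The right adjoint of $F\colon\Ind\cS\to\Ind\cD$ is
\[
G(M)=\map(H(-),M),
\]
and it preserves colimits.

\begin{prop}\label{prop:localization}
The functor $Q$ exhibits $\cC$ as the quotient of $\cS$ by a thick subcategory $\cT$. This subcategory has a bounded $t$-structure, and $L$ induces an equivalence from $\cF/\cN\simeq\cA$ to its heart.
\end{prop}

\begin{proof}
By \eqref{eq:threeterm}, a presheaf is right orthogonal to all shifts of objects of $\cF$ exactly when it is an exact functor. The exact presheaves form $\Ind\cC=\cX$. So $\cC\simeq\cP^\omega/\langle\cF\rangle$, and we may take $\cT=\langle\cF\rangle/\langle\cN\rangle$. Now $\langle\cF\rangle$ consists of the bounded presheaves with homotopy in $\cF$, and $\langle\cN\rangle$ consists of those with homotopy in the Serre subcategory $\cN$. A quotient of this form inherits a bounded $t$-structure whose heart is the Serre quotient; see \cite[Section 2]{AGH}.
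\end{proof}

We next compute the unit and counit of the adjunction between $F$ and $G$. Let $\rho$ be the autoequivalence $N\mapsto\Sigma N(\Sigma -)$ of $\cP$. We have
\[
\rho\nu y\simeq\tau_{\geq1}\nu y\simeq\Sigma\nu(\Sigma^{-1}y).
\]
So $\rho$ preserves $\langle\cN\rangle$ and acts on $\cS$, and $F\rho\simeq\Sigma\sigma^{-1}F$.

\begin{lemma}\label{lem:unit}
There are natural equivalences
\begin{enumerate}
\item $LM\simeq G(\widehat HM)$ for $M\in\cF$,
\item $\fib(\id\to GF)\simeq\rho$,
\item $\fib(FG\to\id)\simeq\Sigma^2\sigma^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homotopy presheaves of $G(\widehat HM)$ are $\pi_{-s}=\Ext^s(H(-),\widehat HM)$ for $0\leq s\leq d$. These are the derived functors of the right adjoint of $\widehat H$. Since $\widehat H$ is exact and the counit is an isomorphism, $\widehat H$ kills them for $s>0$, and it inverts the unit $M\to\Hom(H(-),\widehat HM)$. Hence $L$ inverts the resulting map $M\to G(\widehat HM)$. The target is local, which proves (1).

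For $y\in\cC$, the unit $\nu y\to GFL\nu y=G(Hy)$ has coconnective target. It therefore factors uniquely through $\pi_0\nu y$, by way of the map in (1). After applying $L$, its fiber is $L\tau_{\geq1}\nu y\simeq\rho L\nu y$, naturally in $y$. Both sides of (2) preserve colimits, so this proves (2).

For (3), let $M\in\cF$ be presented by a cofiber sequence $x\to y\to z$. By (1) and \eqref{eq:threeterm}, $FG(\widehat HM)$ is the complex $Hx\to Hy\to Hz$ in degrees $2,1,0$, and the counit is the projection onto its zeroth homology $\widehat HM$. The first homology vanishes. The second is
\[
\ker(Hx\to Hy)\cong\coker(H\Sigma^{-1}y\to H\Sigma^{-1}z)\cong\sigma^{-1}\widehat HM .
\]
Every morphism of $\cF$ lifts to a map of cofiber sequences, so this isomorphism is natural on $\cF$, and hence on $\cA=\cF/\cN$. Thus (3) holds on $\cA$. An exact functor on $\cD$ is determined by its restriction to $\cA$ \cite[Section 7.4]{BCKW}, so (3) holds on $\cD$ and on $\Ind\cD$.
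\end{proof}

Adams resolutions give the following description of mapping spectra in $\cS$.

\begin{lemma}\label{lem:maps}
The functor $L\nu$ takes $H$-exact sequences in $\cX$ to cofiber sequences, and each $\nu x_I$ is local. For $x\in\cC$ and $y\in\cX$, the spectrum $(L\nu y)(x)$ is $(-d)$-connective, and the natural map $(L\nu y)(x)\to\map(x,y)$ is an isomorphism on $\pi_i$ for $i\geq0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:threeterm}. The functor $\map(-,x_I)$ takes an $H$-exact sequence to a fiber sequence that is short exact on homotopy groups. The connective covers then form a fiber sequence, so $\nu x_I$ is local.

Let $e\leq d$ be the injective dimension of $Hy$. We prove the remaining claims, with $e$ in place of $d$, by induction on $e$. If $e=0$ then $y\simeq x_{Hy}$, since $H$ is conservative, and we are done. Otherwise, embed $Hy$ in an injective $I$ to get an $H$-exact sequence $y\to x_I\to y'$ in which $Hy'$ has injective dimension $e-1$. Apply $L\nu$, and use the long exact sequence and the five lemma.
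\end{proof}

The next definition measures how far a functor is from being the truncation map of a connective ring spectrum with many objects.

\begin{defn}\label{defn:width}
Let $F\colon\cS\to\cD$ be any exact functor of small stable $\infty$-categories whose image generates $\cD$. Put
\[
h(x,y)=\map(x,y)\oplus\Sigma^{-1}\fib\bigl(\map(x,y)\to\map(Fx,Fy)\bigr).
\]
Let $\cE\subset\cS$ be a generating full subcategory that contains $0$ and is closed under extensions. An \emph{inflation} is a map in $\cE$ with cofiber in $\cE$. We say that $F$ has \emph{width at most $d$} with respect to $\cE$ if, for all $x,y\in\cE$,
\begin{itemize}
\item[(W1)] $h(x,y)$ is $(-d)$-connective, and
\item[(W2)] each class in $\pi_ih(x,y)$ with $i<0$ is killed by some inflation $y\to y'$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:width}
The functor $F$ of Definition \ref{defn:S} has width at most $d$ with respect to the essential image $\cE$ of $L\nu\colon\cC\to\cS$.
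\end{prop}

\begin{proof}
By Lemma \ref{lem:freyd}, each $M\in\cA$ is a quotient of an object of $H(\cC)$, and so has a left resolution by such objects. Since $\Ext^{d+1}=0$, the object $M$ is a retract in $\cD$ of the part of this resolution in degrees at most $d$. Thus the image of $F$ generates $\cD$. By construction $\cE$ generates $\cS$.

Lemma \ref{lem:unit}(2) gives $h(L\nu x,L\nu y)\simeq\bigl(L\nu(y\oplus\Sigma^{-1}y)\bigr)(x)$, so (W1) follows from Lemma \ref{lem:maps}. The right hand side is defined for all $y\in\cX$, preserves filtered colimits in $y$, and is connective for $y=x_I$. Given $y\in\cC$, choose a map $y\to x_I$ that is injective on $H$, and write $x_I$ as a filtered colimit of compact objects $y'$ under $y$. A class of negative degree dies in some $y'$. The map $y\to y'$ is injective on $H$, so $L\nu y\to L\nu y'$ has cofiber $L\nu(y'/y)$ and is an inflation. This proves (W2).

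It remains to see that $\cE$ is closed under extensions. Given $\delta\colon L\nu x\to\Sigma L\nu y$, choose $y\to y'$ as above killing $\delta$. Then $\delta$ lifts to a map $L\nu x\to L\nu(y'/y)$, which by Lemma \ref{lem:maps} comes from a map $x\to y'/y$. Let $w$ be the pullback of $y'$ along this map. The sequence $y\to w\to x$ is $H$-exact, and $L\nu$ takes it to a cofiber sequence with boundary map $\delta$.
\end{proof}

\section{A trace theorem and a spectral sequence}\label{sect:trace}

We begin with the results from trace theory that we use. A \emph{localizing invariant} is a functor from small stable $\infty$-categories to spectra that takes Verdier quotient sequences to fiber sequences. It is \emph{truncating} if it inverts $R\to\pi_0R$ for every connective $E_1$-ring spectrum $R$. Let $\TC$ denote integral topological cyclic homology \cite{NS}. By the theorems of Dundas--Goodwillie--McCarthy and of Goodwillie, the invariants
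\begin{equation}\label{eq:truncating}
\fib(K\to\TC),\qquad \fib\bigl(K(-)_\Q\to\mathrm{HC}^-(-\otimes\Q)\bigr),\qquad \mathrm{HP}(-\otimes\Q)
\end{equation}
are truncating; see \cite{DGM} and \cite[Section 3]{LT}.

For a colimit preserving endofunctor $\Phi$ of $\Ind\cS$, let $\Tr(\Phi)$ be the topological Hochschild homology of $\cS$ with coefficients in the bimodule $\map(-,\Phi-)$. It can be computed by the cyclic bar construction on any generating set of objects. It preserves colimits in $\Phi$ and satisfies $\Tr(\Phi\Psi)\simeq\Tr(\Psi\Phi)$. For an exact functor $F$ whose extension to Ind-categories has right adjoint $G$, the map $\THH(F)$ is the composite
\[
\Tr(\id)\to\Tr(GF)\simeq\Tr(FG)\to\Tr(\id);
\]
see \cite{HSS}. In this notation $\Theta_j=\Tr(\sigma^{-j})$, formed in $\Ind\cD$.

\begin{thm}\label{thm:width}
Let $F\colon\cS\to\cD$ be a functor of width at most $d$ with respect to $\cE$.
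\begin{enumerate}
\item Every truncating invariant takes $F$ to an equivalence.
\item If $\alpha$ is an autoequivalence of $\cS$ with $\alpha(\cE)=\cE$, then $\Tr(\alpha)$ is $(-d)$-connective.
\end{enumerate}
\end{thm}

For $d=0$, part (1) is due to Elmanto and Sosnilo \cite{ES}. In general it should be regarded as a form of the theorem of Levy and Sosnilo \cite{LS}. Since our hypotheses are phrased for the present application and we also need part (2), a complete proof appears in Appendix \ref{appendix}.

We now return to the functor $F$ attached to a regular homology theory.

\begin{defn}
Let $\THH^+(\cC)$ be the fiber of $\THH(\cS)\to\THH(\cD)$ in cyclotomic spectra, and let $\TC^+(\cC)=\TC(\THH^+(\cC))$. The functor $Q$ induces a map $\THH^+(\cC)\to\THH(\cC)$. These objects depend on $H$, which we omit from the notation.
\end{defn}

\begin{thm}\label{thm:main}
For every regular homology theory there is a fiber sequence
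\[
\TC^+(\cC)\longrightarrow K(\cC)\longrightarrow\Kbar(\cA).
\]
The first map, followed by the cyclotomic trace, is induced by $\THH^+(\cC)\to\THH(\cC)$. On $\pi_0$ the second map takes $[x]$ to $[Hx]$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:localization} there is a fiber sequence $K(\cT)\to K(\cS)\to K(\cC)$. By Lemma \ref{lem:unit}(1), $G$ restricts to a $t$-exact functor $\cD\to\cT$ that is an equivalence on hearts. The nonconnective theorem of the heart \cite{Bar}, \cite[Theorem 1.3]{AGH} says that a small stable $\infty$-category with a bounded $t$-structure and Noetherian heart has the same $K$-theory as its heart. Hence $K(\cA)\simeq K(\cD)\simeq K(\cT)$.

Consider the composable maps
\[
K(\cD)\xrightarrow{\ G\ }K(\cS)\xrightarrow{\ F\ }K(\cD).
\]
The first has cofiber $K(\cC)$. By Lemma \ref{lem:unit}(3) and additivity, the composite is $1+\sigma^{-1}=(1+\sigma)\sigma^{-1}$, whose cofiber is $\Kbar(\cA)$. So $F$ induces a map $K(\cC)\to\Kbar(\cA)$ whose fiber is the fiber of $K(F)$. By Proposition \ref{prop:width} and Theorem \ref{thm:width}(1), the cyclotomic trace identifies this with the fiber of $\TC(F)$, which is $\TC^+(\cC)$. The last two assertions follow from naturality of the trace and the formulas $QL\nu x=x$ and $FL\nu x=Hx$.
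\end{proof}

Next we construct the filtration. This also shows that $\THH^+(\cC)$ is bounded below, and so completes the proof of Theorem \ref{thm:A}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $T_j=\Tr(\rho^j)$ for $j\in\Z$. Since $F\rho^j\simeq\Sigma^j\sigma^{-j}F$, the unit and counit give maps
\[
T_j\longrightarrow\Tr(\rho^jGF)\simeq\Tr(\Sigma^j\sigma^{-j}FG)\longrightarrow\Sigma^j\Theta_j .
\]
Define $\Fil^{j+1}$ to be the fiber of the composite. For $j=0$ the composite is $\THH(F)$, so $\Fil^1=\THH^+(\cC)$. By Lemma \ref{lem:unit}, the first map has fiber $T_{j+1}$ and the second has fiber $\Sigma^{j+2}\Theta_{j+1}$. We obtain a tower
\[
\cdots\to\Fil^{j+1}\to T_j\to\Fil^j\to T_{j-1}\to\cdots
\]
with $T_j/\Fil^{j+1}\simeq\Sigma^j\Theta_j$ and $\Fil^j/T_j\simeq\Sigma^{j+1}\Theta_j$. This gives the stated cofiber sequences.

The autoequivalence $\Sigma^{-1}\rho$ preserves $\cE$, so $T_j$ is $(j-d)$-connective by Theorem \ref{thm:width}(2). The identity of $\cD$ has width at most $d$ with respect to $\cA$, because every Yoneda extension of positive degree is killed by a monomorphism. Hence $\Theta_j$ is $(-d)$-connective, and $\Fil^j$ is $(j-d)$-connective.

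Finally, the presheaves $\rho^j\nu y$ form the Whitehead tower of $\map(-,y)$. The colimit of the functors $\rho^j$ as $j\to-\infty$ is therefore the localization of $\Ind\cS$ onto $\cX$. By cyclic invariance its trace is $\THH(\cC)$, so the filtration is exhaustive.
\end{proof}

In particular there is a spectral sequence with $E^1$-term $\bigoplus_{j\geq1}\pi_*(\Fil^j/\Fil^{j+1})$ abutting to $\pi_*\THH^+(\cC)$. Only finitely many $j$ contribute in each degree, so it converges strongly. The following consequence transfers information from $\Theta_j$ to $K$-theory.

\begin{cor}\label{cor:range}
Let $H$ be regular of dimension at most $d$.
\begin{enumerate}
\item Suppose $\cA$ is a product of $q$ subcategories that are cyclically permuted by $\sigma$. Then $\TC^+(\cC)$ is $(q-d-2)$-connective.
\item If $\pi_*\Theta_j$ is $p$-power torsion for all $j\geq1$, then so is $\pi_*\TC^+(\cC)$.
\end{enumerate}
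\end{cor}

\begin{proof}
Applying Theorem \ref{thm:width}(1) to the three invariants in \eqref{eq:truncating}, and using the fiber sequence $\Sigma\mathrm{HC}\to\mathrm{HC}^-\to\mathrm{HP}$, gives
\begin{equation}\label{eq:rational}
\TC^+(\cC)_\Q\simeq\fib\bigl(K(F)\bigr)_\Q\simeq\Sigma\bigl(\THH^+(\cC)_\Q\bigr)_{hS^1}.
\end{equation}
In case (1), the cyclic bar construction for $\Theta_j$ vanishes unless $q$ divides $j$. Thus $\THH^+(\cC)\simeq\Fil^q$ is $(q-d)$-connective. By \eqref{eq:rational}, $\pi_i\TC^+(\cC)$ is torsion for $i\leq q-d$. For each prime $\ell$, the functor $\TC(-)/\ell$ lowers connectivity by at most one \cite[Section 2]{CMM}. So $\pi_i\TC^+(\cC)$ has no $\ell$-torsion for $i<q-d-2$, and (1) follows.

In case (2), the homotopy of $\THH^+(\cC)$ is $p$-power torsion by Theorem \ref{thm:B}. Hence $\TC^+(\cC)/\ell=0$ for $\ell\neq p$, and $\TC^+(\cC)_\Q=0$ by \eqref{eq:rational}.
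\end{proof}

\section{Computational results for chromatic localizations}\label{sect:computations}

To apply Theorem \ref{thm:main} we must compute its algebraic term. For a spectrum $Y$, write $Y[\sigma^{\pm1}]=\bigoplus_\Z Y$ for the induced spectrum with $\Z$-action. The cofiber of $1+\sigma$ on it is $Y$, and $\sigma$ induces $-1$ on this cofiber.

Let $\cA^j$ be the category of finitely generated $I_j$-power torsion $E_*E$-comodules. Thus $\cA^0$ occurs in Example \ref{ex:Ln}, $\cA^n$ occurs in Example \ref{ex:Kn}, and $\cA^{n+1}=0$.

\begin{prop}\label{prop:algebraic}
For every prime $p$ and $1\leq j\leq n$,
\[
\Kbar(\cA^j)\simeq K(\F_p)\oplus\Sigma K(\F_p)
\qquad\text{and}\qquad
\Kbar(\cA^0)\simeq K(\Z_{(p)})\oplus\Sigma K(\F_p).
\]
The first summands are included by $V\mapsto V\otimes E_*/I_j$ and $V\mapsto V\otimes E_*$, respectively.
\end{prop}

\begin{proof}
We first describe $\cA^j/\cA^{j+1}$ for $0\le j\le n$. By (HS1) and (HS2), each nonzero subcomodule of $E_*/I_j$ contains a power of $v_j$. Also, $E_*/I_j$ has no $v_j$-torsion. So it becomes simple in the quotient, and its graded endomorphism ring there is obtained by inverting $v_j$ in its primitives. This ring is $\Q$ for $j=0$ and $\F_p[v_j^{\pm1}]$ otherwise. By (HS1), every object of the quotient has finite length, with composition factors among the shifts of $E_*/I_j$. D\'evissage gives
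\[
K_*(\cA^j/\cA^{j+1})\cong
\begin{cases}
K_*(\Q)[\sigma^{\pm1}], & j=0,\\
K_*(\F_p)[\sigma^{\pm1}]/(1-\sigma^{2p^j-2}), & 1\leq j\leq n.
\end{cases}
\]

For $1\leq j\leq n+1$, let $e_j\colon K(\F_p)\to K(\cA^j)$ be induced by $V\mapsto V\otimes E_*/I_j$. For $j\le n$, additivity applied to \eqref{eq:koszul} gives a commutative square of spectra with $\Z$-action
\[
\xymatrix@C=5em{
K(\F_p)[\sigma^{\pm1}]\ar[r]^{1-\sigma^{2p^j-2}}\ar[d]_{e_{j+1}} & K(\F_p)[\sigma^{\pm1}]\ar[d]^{e_j}\\
K(\cA^{j+1})\ar[r] & K(\cA^j).
}
\]
Equivariance requires no further data, because the upper left corner is induced. The top map is injective on homotopy groups. By Quillen's localization theorem and the calculation above, the induced map of horizontal cofibers is an equivalence. So the square is a pushout.

Now take cofibers of $1+\sigma$, and write $\bar e_j\colon K(\F_p)\to\Kbar(\cA^j)$ for the resulting maps. The top map becomes null, since $2p^j-2$ is even. Therefore
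\[
\Kbar(\cA^j)\simeq K(\F_p)\oplus\cofib(\bar e_{j+1}),
\]
with $\bar e_j$ the inclusion of the first summand. It follows that
\[
\cofib(\bar e_j)\simeq\cofib(\bar e_{j+1})\simeq\dots\simeq\cofib(\bar e_{n+1})=\Sigma K(\F_p),
\]
which proves the first formula.

The exact functor $V\mapsto V\otimes E_*$ on finitely generated $\Z_{(p)}$-modules maps the localization sequence $K(\F_p)\to K(\Z_{(p)})\to K(\Q)$ to that of $\cA^1\subset\cA^0$. After inducing up to $\Z$-actions, it is an equivalence on third terms. Thus $\Kbar(\cA^0)$ is the pushout of $K(\F_p)\to K(\Z_{(p)})$ along the split inclusion $\bar e_1$. This gives the second formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The two fiber sequences follow from Theorem \ref{thm:main} and Proposition \ref{prop:algebraic}, using Proposition \ref{prop:space} for (1) and Example \ref{ex:Kn} for (2). Since $L_n$ is smashing,
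\[
\THH(L_n\Sigma^\infty_+\Omega X)\simeq L_n\THH(\Sigma^\infty_+\Omega X)\simeq L_n\coTHH(\Sigma^\infty_+X).
\]
The second equivalence is the theorem of Malkiewich and Hess--Shipley recalled in \cite[Section 5]{BGHSZ}. Theorem \ref{thm:B} provides the filtration in (1).

For (3), note that $E_*$ and $E_*E$ are concentrated in degrees divisible by $2p-2$. Comodules therefore split according to degree modulo $2p-2$. Corollary \ref{cor:range}(1), with $q=2p-2$ and $d=n^2+n$, gives the vanishing range.

In the $K(n)$-local case all mapping spectra in $\cD$ have $p$-power torsion homotopy, and so do the $\Theta_j$. In the $E(n)$-local case the objects $\sigma^iE_*$ generate $\cD$, by (HS1) and \eqref{eq:koszul}. The mapping spectrum between two different generators has $p$-power torsion homotopy, since $\Ext_{E_*E}^{*,*}(E_*,E_*)\otimes\Q$ is $\Q$ in bidegree $(0,0)$. For $j\neq0$, every summand of the cyclic bar construction for $\Theta_j$ has such a spectrum as a tensor factor. In both cases Corollary \ref{cor:range}(2) applies.
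\end{proof}

\begin{cor}
If $p>n+1$, then
\[
K_i(L_n\sphere)[1/p]\cong\bigl(K_i(\Z_{(p)})\oplus K_{i-1}(\F_p)\bigr)[1/p]
\]
for all $i$. If $p-1$ does not divide $n$, then
\[
K_i(\Sp^\omega_{K(n)})[1/p]\cong\bigl(K_i(\F_p)\oplus K_{i-1}(\F_p)\bigr)[1/p]
\]
for all $i$. Both isomorphisms hold without inverting $p$ when $i<2p-n^2-n-4$.
\end{cor}

\begin{ex}
Suppose $2p>n^2+n+4$, which implies $p>n+1$. Then the negative $K$-groups of $L_n\sphere$ and of $\Sp^\omega_{K(n)}$ vanish, and both Grothendieck groups are $\Z$. For $L_n\sphere$ the generator is the unit object. For a compact $K(n)$-local spectrum $x$, the class $[x]$ is the number of composition factors of $E_*x$ in even degrees minus the number in odd degrees. If $2p>n^2+n+5$, then
\[
K_1(L_n\sphere)\cong\Z_{(p)}^\times\oplus\Z,\qquad K_1(\Sp^\omega_{K(n)})\cong\F_p^\times\oplus\Z .
\]
\end{ex}

For Johnson--Wilson theory itself, no restriction on the prime is needed.

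\begin{ex}
Apply Example \ref{ex:ring} to $R=E(n)$. The categories of finitely generated graded modules over $\Z_{(p)}[v_1,\dots,v_n]$ and over its quotient by $v_n$ both have $K$-theory $K(\Z_{(p)})[\sigma^{\pm1}]$ \cite[Section 6]{Qui}. By localization, d\'evissage and additivity, $K(\cA)$ is the cofiber of $1-\sigma^{2p^n-2}$ on this spectrum. Theorem \ref{thm:main} gives a fiber sequence
\[
\TC^+\longrightarrow K(E(n))\longrightarrow K(\Z_{(p)})\oplus\Sigma K(\Z_{(p)})
\]
for all $p$ and all $n\geq1$. This serves as a substitute for the localization sequence disproved in \cite{ABG}.
\end{ex}

\appendix
\section{Proof of Theorem \ref{thm:width}}\label{appendix}

Let $F\colon\cS\to\cD$ have width at most $d$ with respect to $\cE$. Extend $F$ to Ind-categories, and define $h(N,M)$ for $N,M\in\Ind\cS$ by the formula of Definition \ref{defn:width}. This functor takes colimits in $N$ to limits, and it preserves colimits in $M$ when $N\in\cS$.

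Fix an uncountable regular cardinal $\kappa$ larger than the number of equivalence classes of objects of $\cE$ and larger than the cardinality of each $\pi_*h(x,y)$ with $x,y\in\cE$. Call $N\in\Ind\cS$ \emph{filtered} if it is the last term of a continuous chain
\[
0=N_0\to N_1\to\dots\to N_\lambda=N,\qquad \lambda<\kappa,
\]
with every $N_{\beta+1}/N_\beta$ in $\cE$. The filtered objects form an essentially small category closed under extensions. Say that $M$ has \emph{dimension at most $e$} if $h(x,M)$ is $(-e)$-connective for all $x\in\cE$, and call $M$ \emph{acyclic} if it has dimension at most zero. By (W1), filtered objects have dimension at most $d$.

\begin{lemma}\label{lem:filtered}
Let $N$ be filtered.
\begin{enumerate}
\item Every map $s\to N$ with $s\in\cS$ factors through a map $x\to N$ such that $x\in\cE$ and $N/x$ is filtered.
\item If $M$ has dimension at most $e$, then $h(N,M)$ is $(-e)$-connective.
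\item There is a map $N\to I$ with filtered cofiber such that $I$ is filtered and acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by induction on $\lambda$, the case $\lambda=0$ being trivial. If $\lambda$ is a limit ordinal, then $s\to N$ factors through some $N_\beta$ with $\beta<\lambda$. Choose $x\to N_\beta$ by induction. Then $N/x$ is an extension of $N/N_\beta$ by $N_\beta/x$, and is filtered. If $\lambda=\beta+1$, let $s'$ be the fiber of $s\to N/N_\beta$. By induction, $s'\to N_\beta$ factors through some $x'\in\cE$ with $N_\beta/x'$ filtered. The pushout $x=x'\amalg_{s'}s$ is an extension of $N/N_\beta$ by $x'$. So $x\in\cE$ and $N/x\simeq N_\beta/x'$.

For (2), the spectra $h(N_\beta,M)$ form a continuous tower that starts at zero and has $(-e)$-connective successive fibers. Given a map $S^i\to h(N,M)$ with $i<-e$, one constructs compatible nullhomotopies by transfinite induction. The obstructions lie in $\pi_i$ of the fibers, and so vanish.

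For (3), there are fewer than $\kappa$ classes of negative degree in the spectra $h(x,N)$ with $x\in\cE$. By (1), each comes from $h(x,y)$ for some map $y\to N$ with $y\in\cE$. By (W2) it is killed by an inflation $y\to y'$. Push out $N$ along the sum of these inflations. This kills all the classes and has filtered cofiber. Repeat countably many times, and let $I$ be the colimit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
We use induction on $d$. Suppose $d=0$. Mapping spectra between objects of $\cE$ are then connective, and $F$ acts on them with $1$-connective fibers. So $\cE$ and $F(\cE)$ are generating additive subcategories with connective mapping spectra, and $F$ induces an equivalence between their homotopy categories. The theorem of Elmanto and Sosnilo \cite{ES} says that truncating invariants invert any such functor. This gives (1). The cyclic bar construction on $\cE$ gives (2).

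Suppose $d>0$. Let $\cW\subset\Ind\cS$ be the thick subcategory generated by the filtered acyclic objects, and let $\cW'\subset\Ind\cD$ be the thick subcategory generated by $F(\cW)$. If $N$ is filtered of dimension at most $e$, with $e\geq1$, and $N\to I$ is as in Lemma \ref{lem:filtered}(3), then $I/N$ is filtered of dimension at most $e-1$. It follows that $\cW$ contains every filtered object. In particular $\cS\subset\cW$ and $\cD\subset\cW'$, and we have a map of quotient sequences
\[
\xymatrix{
\cS\ar[r]\ar[d]_F & \cW\ar[r]\ar[d] & \cW/\cS\ar[d]^{F_1}\\
\cD\ar[r] & \cW'\ar[r] & \cW'/\cD .
}
\]
By Lemma \ref{lem:filtered}(2), the middle functor has width zero with respect to the filtered acyclic objects.

Let $\cE_1\subset\cW/\cS$ be the essential image of the filtered objects of dimension at most $d-1$. It generates $\cW/\cS$, and the image of $F_1$ generates $\cW'/\cD$. We claim that $F_1$ has width at most $d-1$ with respect to $\cE_1$.

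Let $N$ and $M$ be filtered of dimension at most $d-1$. By \cite[Theorem I.3.3]{NS}, the mapping spectrum from $N$ to $M$ in $\cW/\cS$ is the filtered colimit of the spectra $\map(N,M/s)$ over $s\in\cS_{/M}$. The analogous formula holds in $\cW'/\cD$. The functor $\cS_{/M}\to\cD_{/FM}$ is cofinal, because $FM$ is the filtered colimit of the objects $Fs$ in $\Ind\cD$. Writing $h_1$ for the functor $h$ attached to $F_1$, we get
\[
h_1(N,M)\simeq\colim_{s\in\cS_{/M}}h(N,M/s).
\]
By Lemma \ref{lem:filtered}(1), each homotopy class of $h_1(N,M)$ comes from $h(N,M/x)$ for some $x\in\cE$ with $M/x$ filtered. The object $M/x$ is equivalent to $M$ in $\cW/\cS$. It has dimension at most $d-1$, since both $M$ and $\Sigma x$ do.

Lemma \ref{lem:filtered}(2) now gives (W1). For (W2), choose $M/x\to I$ as in Lemma \ref{lem:filtered}(3). This map becomes an inflation in $\cE_1$, and $h(N,I)$ is connective. Finally, a map $N\to\Sigma M$ in $\cW/\cS$ is represented by a map $N\to\Sigma(M/x)$ in $\cW$. Its fiber is an extension of $N$ by $M/x$, and so is filtered of dimension at most $d-1$. Thus $\cE_1$ is closed under extensions, and the claim is proved.

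By induction a truncating invariant inverts the middle and right hand functors in the diagram. It therefore inverts $F$, which proves (1).

For (2) we may replace $F$ by the identity of $\cS$, which also has width at most $d$ with respect to $\cE$. Then $\alpha$ preserves filtered objects and their dimensions. So it acts on $\cW$ and on $\cW/\cS$, preserving the filtered acyclic objects and $\cE_1$. The identity of $\Ind\cW$ is an extension of the projections onto $\Ind(\cW/\cS)$ and $\Ind\cS$. Composing with $\alpha$ and using cyclic invariance gives a cofiber sequence
\[
\Tr(\alpha|_\cS)\longrightarrow\Tr(\alpha|_\cW)\longrightarrow\Tr(\alpha|_{\cW/\cS}).
\]
By induction the middle term is connective and the right hand term is $(1-d)$-connective. Hence the left hand term is $(-d)$-connective.
\end{proof}

\end{document}
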